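\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\W{\mathbb W}
\def\GR{G_{\mathbb R}}
\def\g{\mathfrak g}
\def\vv{\mathfrak v}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\m{\mathfrak m}
\def\HC{\mathcal{HC}}
\def\HH{\mathcal H}
\def\M{\mathcal M}
\def\IC{\mathcal S}
\def\X{\mathcal X}
\def\eps{\varepsilon}
\def\vt{\vartheta}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Ind{\operatorname{Ind}}
\def\Ad{\operatorname{Ad}}
\def\rad{\operatorname{rad}}

\begin{document}

\title[Projective modules and Soergel's conjecture]
{Projective Harish-Chandra modules and\\ Soergel's conjecture for real reductive groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

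\begin{abstract}
Let $\GR$ be the group of real points of a connected reductive algebraic group.
We prove that the category of Harish-Chandra modules for $\GR$ with a given
generalized infinitesimal character is equivalent to the category of
finite-dimensional nilpotent modules over the equivariant Ext algebra of the
corresponding simple perverse sheaves on the space of Langlands parameters.

This is a conjecture of Soergel, proved for quasi-split groups by Bezrukavnikov
and Vilonen. We make no assumption on the real form or on the infinitesimal
character. On simple objects the equivalence is the local Langlands
correspondence. It yields a Peter-Weyl theorem for $\GR$ in which the
multiplicity spaces are given by Ext groups of perverse sheaves.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction.}

The space of matrix elements of a category of representations is controlled by
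the endomorphism algebra of a projective generator. For finite-dimensional
representations of a complex simple group this algebra is semisimple, and one
gets the Peter-Weyl theorem. Styrkas \cite{St} treated a case which is not
semisimple. He identified the regular functions on the big cell $G_0$ with the
matrix elements of the integral blocks of the category $\mathcal O$, and obtained
\begin{equation}\label{eq:styrkas}
\mathfrak R(G_0)\cong\bigoplus_\lambda
\mathcal P_\lambda^*\otimes_{\End(\mathcal P_\lambda)}\mathcal P_\lambda ,
\end{equation}
where $\mathcal P_\lambda$ is the projective generator of a block. The Loewy
layers of \eqref{eq:styrkas} are read off from the grading on
$\End(\mathcal P_\lambda)$, which is an Ext algebra of perverse sheaves
\cite{So1,BGS}. Styrkas asked how these results fit into mixed geometry.

For the regular representation of a real reductive group $\GR$, the role of a
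block of $\mathcal O$ is played by the category $\HC_\lambda$ of Harish-Chandra
modules of finite length with generalized infinitesimal character $\lambda$.
Adams, Barbasch and Vogan \cite{ABV} attach to each simple module
$L_\gamma\in\HC_\lambda$ a simple equivariant perverse sheaf $\IC_\gamma$ on a
space of Langlands parameters. Vogan's character duality \cite{V2} computes the
characters of the $L_\gamma$ from the stalks of the $\IC_\gamma$. Soergel
\cite{So3} conjectured that these sheaves determine the category itself:
\begin{equation}\label{eq:conj}
\HC_\lambda\ \cong\ \text{finite-dimensional nilpotent modules over }
\bigoplus_{\gamma,\delta}\Ext^\bullet(\IC_\gamma,\IC_\delta).
\end{equation}
He proved this for tori, for $SL(2,\mathbb R)$ and for complex groups.
Bezrukavnikov and Vilonen \cite{BV} proved it for quasi-split groups, and Ionov
and Yun \cite{IY} gave another approach to that case. A description of the
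geometric side by bimodules is studied in \cite{LR}. To our knowledge the
conjecture has remained open for groups which are not quasi-split.

In this paper we prove \eqref{eq:conj} for every $\GR$ and every $\lambda$,
integral or not, regular or singular (Theorem~\ref{thm:main}). The analogue of
\eqref{eq:styrkas} for $\GR$, with its layers described geometrically, follows
(Corollary~\ref{cor:PW}).

The proofs for $\mathcal O$ and for quasi-split groups rest on the big projective
modules, or equivalently on a Whittaker functor which is fully faithful on
projectives. If $\GR$ is not quasi-split there are no generic representations,
and this functor is zero. We start from the smallest projective modules instead.
These are the deformed principal series with dominant parameter, and they generate
all projectives under the action of Soergel bimodules. On the geometric side they
correspond to clean sheaves, and the other principal series correspond to
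hyperbolic localization functors.

We show that on each side the morphisms are generated by morphisms of bimodules
and by intertwining operators of rank one. The two categories can then differ in
only two ways: by the order of vanishing of the square of an intertwining
operator, and by a $2$-cocycle on the little Weyl group. We rule out both, using
character duality together with the grading on the geometric side.

Several ideas are borrowed. Comparing deformed categories in codimension one is
the method of \cite{So1,AJS}, also used in \cite{St}. The bases in
Proposition~\ref{prop:basis} are modelled on light leaves \cite{LW}. The treatment
of the cocycle follows the pattern of the $R$-group of Knapp and Stein \cite{KS}.

\section{Notation and preliminaries.}

\subsection{Harish-Chandra modules and Soergel bimodules}\label{sec:HC}

Let $G$ be the complexification of $\GR$, with Lie algebra $\g$, and let
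$K\subset\GR$ be a maximal compact subgroup. Let $V$ be the dual of the abstract
Cartan algebra, and fix $\lambda\in V$. Denote by $\Delta$ the set of roots
$\alpha$ with $\langle\lambda,\alpha^\vee\rangle\in\Z$, and by $W$ its Weyl group.
\emph{Until Section~\ref{sec:sing} we assume that $\lambda$ is regular.} Then
$\lambda$ determines positive roots $\Delta_+$ and simple reflections $S\subset W$.
For $J\subset S$ we have $W_J$ and $\Delta_J$.

We identify the completion of the center $Z(\g)$ at $\lambda$ with the algebra
$R=\C[[V]]$ of formal functions on $V$, by translating $\lambda$ to $0$. By
Harish-Chandra's finiteness theorems, each simple module $L_\gamma\in\HC_\lambda$
has a projective cover $P_\gamma$ among the finitely generated
$(\mathcal U(\g)\otimes_{Z(\g)}R,K)$-modules, and
\[
\mathcal A_\lambda=\End(\mathcal P_\lambda),\qquad
\mathcal P_\lambda=\textstyle\bigoplus_\gamma P_\gamma,
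\]
is a finite $R$-algebra. Its finite-dimensional right modules form a category
equivalent to $\HC_\lambda$. Let $\M$ be the category of finite sums of the
$P_\gamma$.

Let $\HH$ be the monoidal category of Soergel bimodules over $R$, generated by
$B_s=R\otimes_{R^s}R$ for $s\in S$, and let $\HH_J$ be generated by the $B_s$ with
$s\in J$. We write tensor products as juxtaposition. The indecomposable objects
are $B_w$, $w\in W$, and the dual $B_w^*$ is $B_{w^{-1}}$. Let $R_w$ be the
bimodule of the graph of $w$, so that $R_wR_{w'}=R_{ww'}$. There is an exact
sequence
\[
0\to R\xrightarrow{\ \eta\ }B_s\to R_s\to0 .
\]
The composition of $\eta$ with the multiplication $B_s\to R$ is $\alpha_s^\vee$.
The map $B_s\eta:B_s\to B_sB_s$ is split injective with complement $B_s$. We write
$D_w$ for the product of the $B_s$ along a reduced word for $w$. The natural
surjection $p:D_w\to R_w$ factors through the summand $B_w$. Hence different
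reduced words are related by morphisms compatible with $p$.

The category $\HH$ acts on $\M$, with $B_s$ acting as the wall-crossing functor.
For integral $\lambda$ this is in \cite{So2}. In general one uses the theorem of
\cite{BF} that two-sided Whittaker reduction is a fully faithful monoidal functor
from the bimodules $F\otimes\mathcal U(\g)$, $\dim F<\infty$, to
$Z(\g)$-bimodules. After completion it is fully faithful on projective functors.
It takes the translations to and from a wall with stabilizer $W_J$ to restriction
and coinduction for $R^{W_J}\subset R$. The monad of this adjunction is the algebra
\[
B_J=\End_{R^{W_J}}(R)\cong R\otimes_{R^{W_J}}R\ \in\HH .
\]

\subsection{Langlands parameters and character duality}

Let $\check H$ be the identity component of the centralizer of
$\exp(2\pi i\lambda)$ in the dual group $\check G$. Its root system is
$\Delta^\vee$. Let $\X$ be its flag variety. The parameter space of \cite{ABV},
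modulo $\check G$, is a finite disjoint union of \emph{components}
$\check K\backslash\X$. Here $\check K$ is the centralizer in $\check H$ of an
element $y\in{}^LG\setminus\check G$ with $y^2=\exp(2\pi i\lambda)$.

Fix a strong real form defining $\GR$, and replace $\check K$ by its preimage in a
sufficiently large finite cover of $\check G$. The Langlands correspondence
\cite[Theorem 1.18]{ABV} attaches to $L_\gamma$ an orbit $O_\gamma$ and an
irreducible equivariant local system $\mathcal L_\gamma$ on it. Every such pair
comes from some strong real form, and every such local system has rank one. Put
$\IC_\gamma=IC(O_\gamma,\mathcal L_\gamma)$.

Let $\M'$ be the category of finite sums of the $\IC_\gamma$ attached to $\GR$,
with morphisms $\prod_i\Ext^i$ taken in the equivariant derived category. We
identify shifts of the same sheaf, except when we discuss degrees. Hypercohomology
identifies the semisimple $\check H$-equivariant complexes on $\X\times\X$ with
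graded Soergel bimodules \cite{So3}, so $\HH$ acts by convolution.

Let $X_\gamma$ be the standard module with Langlands quotient $L_\gamma$. The
parameter $\gamma$ includes a Cartan subgroup of $\GR$, whose Cartan involution
acts on $V$ by an operator that we denote $-\vt_\gamma$. A root $\alpha$ is
\emph{real} if $\vt_\gamma\alpha=\alpha$, \emph{imaginary} if
$\vt_\gamma\alpha=-\alpha$, and \emph{complex} otherwise. The cross action
$w\times\gamma$ of $W$ satisfies $\vt_{w\times\gamma}=w\vt_\gamma w^{-1}$. We use
character duality in the following form; see \cite{LV}, \cite{V2} and
\cite[Corollary 1.25, Chapters 16, 17]{ABV}.

\begin{enumerate}
\item[(D1)] $[X_\gamma:L_\delta]$ is the total multiplicity of $\mathcal L_\gamma$
in the cohomology sheaves of $\IC_\delta|_{O_\gamma}$. Only degrees of one parity
contribute.
\item[(D2)] The multiplicity $[B_sL_\gamma:L_\delta]$ of $P_\gamma$ in
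$B_sP_\delta$ equals the multiplicity of $\IC_\gamma$ in $B_s\IC_\delta$.
\item[(D3)] On an $\Ad y$-stable Cartan subalgebra of a Borel subalgebra in
$O_\gamma$, identified with $V$, the involution $\Ad y$ is $\vt_\gamma$. The
correspondence respects cross actions and Cayley transforms.
\end{enumerate}
Both (D1) and (D2) also hold for parameters of inequivalent strong real forms, the
multiplicities being zero. In particular $\HH$ preserves $\M'$.

For a real root $\beta\in\Delta$, let $\eps_\gamma(\beta)=\pm1$ be the eigenvalue
of $\Ad y$ on the root space of $\beta^\vee$. Then
$\eps_{w\times\gamma}(w\beta)=\eps_\gamma(\beta)$.

\subsection{Top parameters and the little Weyl group}

We call a parameter $\sigma$ \emph{top} if its Cartan subgroup is maximally split
and $\vt_\sigma\alpha>0$ for all $\alpha\in\Delta_+$ which are not imaginary. The
composition factor $L_\gamma$ occurs once in $X_\gamma$, and the other factors
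have smaller integral length \cite[Chapter 8]{V1}. This length is
$\frac12\#\{\alpha\in\Delta_+:\vt_\gamma\alpha>0\}+\frac12\dim V^{\vt_\gamma}$.
All imaginary roots of $\g$ are integral, and a maximally split Cartan subgroup
has the fewest of them. So a top parameter has the largest length, and
\begin{equation}\label{eq:top}
[X_\gamma:L_\sigma]=\delta_{\gamma,\sigma}\qquad\text{for all }\gamma .
\end{equation}

For $\sigma$ top we put
\[
\vt=\vt_\sigma,\qquad \vv=V^\vt,\qquad A=\C[[\vv]]=R/\q,\qquad
Q=\operatorname{Frac}A,
\]
and let $\m$ be the maximal ideal of $A$. The imaginary roots are those whose
coroots vanish on $\vv$. They form a subsystem $\Delta_I$ with $I\subset S$. Let
$W^I$ be the set of shortest representatives of $W/W_I$. If $w\in W^I$ and
$s\in S$, then either $sw\in W^I$, or $sw=wt$ with $t\in I$.

The \emph{little Weyl group} $\W=\{w\in W^I:w\vt=\vt w\}$ acts faithfully on
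$\vv$. Since the Cartan subgroup is maximally split, $\alpha-\vt\alpha$ is never a
root. So if $\alpha$ is not imaginary, one of $s_\alpha$,
$s_\alpha s_{\vt\alpha}$, $s_{\alpha+\vt\alpha}$ commutes with $\vt$ and acts on
$\vv$ as the reflection in the \emph{wall} $\alpha^\vee=0$. It follows that $\W$ is
the reflection group of these walls. A simple reflection $r\in\W$ fixes a wall
$a_r=0$ of the dominant chamber. The coroots vanishing on this wall form a
subsystem $\Delta_J^\vee$ with $J=J(r)\supset I$. The element $r$ inverts exactly
the positive roots in $\Delta_J\setminus\Delta_I$, and $W_J\cap\W=\{1,r\}$.
Lengths in $W$ add along reduced words in $\W$.

For $w\in W^I$, the parameter $w\times\sigma$ is top exactly when $w\in\W$. We then
write it as $w\sigma$.

\section{Principal series and projective modules.}

We treat $\M$ and $\M'$ in parallel, and write $P_\gamma$ also for
$\IC_\gamma\in\M'$. A \emph{module} over either category is a contravariant
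additive functor $M$, written $X\mapsto\Hom(X,M)$. Objects of the category are
projective modules. The category $\HH$ acts on modules by exact functors, with
$\Hom(X,BM)=\Hom(B^*X,M)$.

\begin{prop}\label{prop:ps}
In each of $\M$ and $\M'$ there are modules $M_w=M^\sigma_w$, for $\sigma$ top and
$w\in W^I$, with the following properties.
\begin{enumerate}
\item[(i)] $M_1^\sigma=P_\sigma$ and $\End(P_\sigma)=A$. Every $P_\delta$ is a
summand of some $BP_\sigma$ with $B\in\HH$ and $\sigma$ top.
\item[(ii)] The action of $R$ on $M_w$ factors through $R/w\q$, and
$\Hom(P_\delta,M_w)$ is free over $R/w\q$ of rank $[X_{w\times\sigma}:L_\delta]$.
\item[(iii)] Let $sw>w$. If $sw\notin W^I$, then $B_sM_w=0$. Otherwise there is an
exact sequence $0\to M_w\xrightarrow{\eta}B_sM_w\to M_{sw}\to0$.
\item[(iv)] For a simple reflection $r\in\W$ there is a morphism
$P_{r\sigma}\to M_r^\sigma$ which becomes invertible when $a_r$ is inverted.
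\end{enumerate}
\end{prop}

\subsection{Deformed principal series}

\begin{proof}[Proof of Proposition~\ref{prop:ps} for $\M$]
Fix a minimal parabolic subgroup $\mathsf{P=MAN}$, a Cartan subgroup of
$\mathsf{MA}$, and a Borel subalgebra $\mathfrak b$ between their complexified Lie
algebras. Let $E$ be an irreducible representation of $\mathsf{MA}$ whose
infinitesimal character $\mu$, taken dominant for $\mathsf M$, is conjugate to
$\lambda$. Let $\hat E=E\otimes\C[[\mathfrak a^*]]$ be its universal deformation,
and let $\Ind_{\mathsf P}\hat E$ be the normalized induced module. Its
$K$-isotypic components are free of finite rank over $\C[[\mathfrak a^*]]$, and
$R$ acts through a surjection onto this ring. Generic principal series are
irreducible, so $\End(\Ind_{\mathsf P}\hat E)=\C[[\mathfrak a^*]]$.

Call $E$ \emph{dominant} if $\mu$ is positive on the integral coroots of
$\mathfrak b$. The parameters of the dominant $E$ are exactly the top parameters.
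Let $E$ be dominant with parameter $\sigma$, and identify $\mu$ with $\lambda$, so
that $\mathfrak a^*=\vv$. For $w\in W^I$ let $E_w$ be obtained by adding
$w^{-1}\lambda-\lambda$ to the highest weight of $E$, and put
$M_w=\Ind_{\mathsf P}\hat E_w$. Its special fiber has the character of
$X_{w\times\sigma}$, which gives (ii).

Let $sw>w$ and $\beta=w^{-1}\alpha_s$. Apply the tensor identity to the
translations to and from the wall, as for parabolic Verma modules
\cite[Chapter 7]{V1}. If $\beta$ is imaginary, then $B_sM_w=0$. Otherwise $B_sM_w$
has a filtration with layers $M_w$ and $M_{sw}$. The submodule is $M_w$, because
$\beta$ is a root of $\mathsf N$. The algebra $R$ acts on $B_sM_w$ through both
sides of $B_s$. The two actions agree on the image of $\eta$. They differ by $s$
on $M_{sw}$, where $\alpha_s^\vee$ is injective. So $\eta$ factors through an
endomorphism of the submodule $M_w$, that is, through an element of $A$. This
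element is a unit, because $B_s\eta$ is split injective. This proves (iii).

Let $\mathsf P'$ be a minimal parabolic subgroup adjacent to $\mathsf P$ along a
hyperplane $a=0$. The intertwining operator
$\Ind_{\mathsf P'}\hat E\to\Ind_{\mathsf P}\hat E$ of \cite{KS}, for any $E$, is
induced from a group of real rank one. Normalize it by a power of $a$ to be regular
and nonzero at the special point. It depends only on the coordinate $a$, so it is
invertible when $a$ is inverted. If no integral coroot restricts to a nonzero
multiple of $a$, the rank one principal series is irreducible
\cite[Theorem 1.1]{SV}, and the operator is an isomorphism.

Next we show that $M_1$ is projective. Let $Y\in\HC_\lambda$, and let $j(Y)$ be the
space of $\mathfrak n$-finite linear functionals on the contragredient of $Y$. The
functor $j$ is exact \cite[Chapter 4]{Wa}. By duality and Frobenius reciprocity,
\[
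\Hom(M_1,Y)=\varinjlim_n\Hom_{\operatorname{Lie}\mathsf P,\,\mathsf M}
\bigl(E\otimes A/\m^n\otimes\C_{-\rho_{\mathsf P}},\ j(Y)\bigr).
\]
The module $j(Y)$ is locally $\mathfrak b$-finite and has generalized
infinitesimal character $\lambda$. Since $\lambda$ is dominant, the generalized
weight space of weight $\lambda-\rho$ is killed by $[\mathfrak b,\mathfrak b]$.
Hence $\Hom(M_1,Y)$ is an isotypic component of this weight space under the
compact part of the Cartan subgroup, and is exact in $Y$. Thus $M_1$ is
indecomposable and projective.

By crossing only nonintegral hyperplanes we can pass to a parabolic subgroup for
which $\operatorname{Re}\lambda|_{\mathfrak a}$ is dominant. So the special fiber
of $M_1$ is $X_\sigma$, and $M_1=P_\sigma$. In the same way, $E_r$ is dominant for
a parabolic subgroup which is separated from $\mathsf P$ by the single integral
hyperplane $a_r=0$. This gives (iv). Finally, by Casselman's subrepresentation
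theorem every simple module is a quotient of some $M_w^\sigma$, hence of
$D_wP_\sigma$. This completes (i).
\end{proof}

\subsection{Hyperbolic localization}

\begin{proof}[Proof of Proposition~\ref{prop:ps} for $\M'$]
By \eqref{eq:top} and (D1), the stalks of $\IC_\sigma$ vanish outside $O_\sigma$.
Its Verdier dual is its complex conjugate, so the costalks vanish as well. Thus
$\IC_\sigma$ is clean, and its Ext algebra is the equivariant cohomology of
$O_\sigma$, which is $\C[\vv]$. The rest of (i) follows from (D2).

Choose a Borel subgroup $\check B\in O_\sigma$ and an $\Ad y$-stable maximal torus
in it. The parabolic subgroup $\check P=\check L\check U\supset\check B$ of type
$I$ is $\Ad y$-stable, and $\check L$ is the centralizer of $\vv$. Let
$\check K_P,\check K_L$ be the corresponding subgroups of $\check K$, and let
$n=\dim\check K/\check K_P$. Then $\IC_\sigma$ is obtained by induction from
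$\check K_P$ to $\check K$, with the shift $[n]$, from a clean simple perverse
sheaf $\mathcal C$ on $\X_L=\check P/\check B$. This sheaf comes from the open
$\check K_L$-orbit.

Let $\nabla_w$ be the costandard perverse sheaf on $\X\times\X$ attached to $w$.
Define
\[
\Hom(X,M_w)=\textstyle\prod_i\Ext^i(X,\nabla_w\star\IC_\sigma).
\]
Let $j$ be the inclusion of $Z_w=\check Pw^{-1}\check B/\check B$ into $\X$. This
is an affine bundle $q:Z_w\to\X_L$ of rank $l(w)$. For a generic dominant
cocharacter in $\vv$, it is the attracting set of a component of the fixed locus.
The sheaf $\nabla_w\star\IC_\sigma$ is induced from $j_*q^*\mathcal C[l(w)]$, so
adjunction gives
\begin{equation}\label{eq:hyp}
\Ext^\bullet(X,\nabla_w\star\IC_\sigma)=
\Ext^\bullet_{\check K_L}\bigl(q_!j^*X,\ \mathcal C[n-l(w)]\bigr).
\end{equation}
The hyperbolic localization $q_!j^*$ preserves purity \cite{Br}. Applying this on
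approximations to the Borel construction, we see that $q_!j^*X$ is a sum of shifts
of simple equivariant perverse sheaves. As $\mathcal C$ is clean, only the shifts
of $\mathcal C$ contribute to \eqref{eq:hyp}. So \eqref{eq:hyp} is free over
$\Ext^\bullet(\mathcal C,\mathcal C)=\C[\vv]$. The Chern classes of $\X$ restrict
on $Z_w$ to the $w$-twists of those of $\X_L$. This proves (ii), apart from the
rank.

If $sw=wt$ with $t\in I$, then $B_s\star\nabla_w\cong\nabla_w\star B_t$, and
$B_t\IC_\sigma=0$ by (D2). If $sw\in W^I$ and $sw>w$, then $\nabla_{sw}$ is the
cone of $\eta:\nabla_w[-1]\to B_s\star\nabla_w$. On $M_w$ the map $\eta$ is
injective, since $\alpha_s^\vee$ is. So the long exact sequence gives (iii). The
rank in (ii) is correct for $w=1$ by (D1). By (iii) and (D2) the ranks obey the
same recursion in $\M$ and $\M'$, so they are correct for all $w$.

Let $w=r$, and let $i:\X_L\to Z_r$ be the fixed component. It is an orbit of the
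$\Ad y$-stable parabolic subgroup $r^{-1}\check Pr$. Inducing $\mathcal C$ from
this subgroup, we get a clean simple perverse sheaf $\IC^-$ with
$\Ext^\bullet(X,\IC^-)=\Ext^\bullet_{\check K_L}(i^*j^*X,\mathcal C[n])$. The
restriction $q_!\to i^*$ defines a morphism of modules $\IC^-\to M_r$. All weights
of $\vv$ on the fibers of $q$ are nonzero multiples of $a_r$. By the localization
theorem the morphism is invertible when $a_r$ is inverted. Then
$\Ext^\bullet(\IC_{r\sigma},\IC^-)\ne0$ by (ii). Both sheaves are clean, so
$\IC^-=\IC_{r\sigma}$. This proves (iv).
\end{proof}

We need two more facts which come from the geometry.

\begin{prop}\label{prop:degree}
Let $r\in\W$ be a simple reflection. Put $d=-\eps_\sigma(\beta)$ if $r=s_\beta$ for
a real root $\beta$, and $d=0$ otherwise. In $\M'$, the generator of
$\Hom(P_{r\sigma},M_r^\sigma)$ has degree $d$.
\end{prop}

\begin{proof}
Let $\mathfrak u$ be the sum of the root spaces for the positive elements of
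$\Delta_J^\vee\setminus\Delta_I^\vee$, where $J=J(r)$. Let $k$ be the dimension of
its $\Ad y$-fixed part. The support of $\IC^-$ meets $Z_r$ in an affine subbundle
of rank $k$. Hence $q_!j^*\IC^-=\mathcal C[n-2k]$, and by \eqref{eq:hyp} the degree
is $l(r)-2k=-\operatorname{tr}(\Ad y\,|\,\mathfrak u)$. Only a real root
$\beta\in\Delta_J$ can contribute to the trace. For such a root
$s_\beta\in W_J\cap\W$, so $s_\beta=r$.
\end{proof}

\begin{prop}\label{prop:one}
Let $J\subset S$, and suppose that all roots in $\Delta_J$ are real for $\gamma$.
There is $\delta$ such that $[X_\gamma:L_\delta]=1$ and such that, in both
categories, $P_\delta$ admits a structure of module over the algebra $B_J$.
\end{prop}

\begin{proof}
Let $\pi$ be the projection from $\X$ to the partial flag variety of type $J$, and
let $x\in O_\gamma$. The Levi subgroup of type $J$ at $x$ and its Borel subgroup
are $\Ad y$-stable. Therefore $\check K_{\pi x}/\check K_x$ is projective, and
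$\pi_0(\check K_x)$ embeds in $\pi_0(\check K_{\pi x})$. So there is an irreducible
equivariant local system $\mathcal L$ on $\pi(O_\gamma)$ whose pullback contains
$\mathcal L_\gamma$. The sheaf $\pi^*IC(\mathcal L)$ is a shift of some
$\IC_\delta$, and hence $\mathcal L$ has rank one. By (D1) we get
$[X_\gamma:L_\delta]=1$.

The object $B_JP_\delta$ is a sum of copies of $P_\delta$ in $\M'$, and by (D2) also
in $\M$. In either category let $E\subset\End(B_JP_\delta)$ be the algebra of
endomorphisms of this free $B_J$-module. By adjunction,
$\End(B_JP_\delta)=\Hom(P_\delta,B_JB_JP_\delta)$, where
$B_JB_J=R\otimes_{R^{W_J}}R\otimes_{R^{W_J}}R$. The central action of $R$ becomes
the action on the middle factor, and $E$ corresponds to the summand
$R\otimes1\otimes R$. Thus $\End(B_JP_\delta)=R\otimes_{R^{W_J}}E$. The two algebras
have the same semisimple quotient, so a primitive idempotent of $E$ remains
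primitive. Its image is a $B_J$-module isomorphic to $P_\delta$.
\end{proof}

\section{Morphisms between projective modules.}

In this section we work in either category. For top parameters $\sigma,\tau$ and
$B\in\HH$, put
\[
F_{\tau\sigma}(B)=\Hom(P_\tau,BP_\sigma).
\]
The algebras $\End(P_\tau)$ and $\End(P_\sigma)$ act on this space, and we write
these actions on the left and on the right respectively. There are products
\[
F_{\upsilon\tau}(B)\times F_{\tau\sigma}(B')\to F_{\upsilon\sigma}(BB'),\qquad
f\cdot g=B(g)\circ f .
\]
By adjunction and Proposition~\ref{prop:ps}(i), the functors $F_{\tau\sigma}$ with
these products determine the category together with its $\HH$-action.

By Proposition~\ref{prop:ps}(ii) and \eqref{eq:top}, the space
$\Hom(P_\tau,M_w^\sigma)$ is zero unless $w\in\W$ and $\tau=w\sigma$. In that case
it is free of rank one over $A$. We choose a generator $e_w=e_{w,\sigma}$, with
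$e_1=1$.

\subsection{Localization}

The action of $\HH$ on modules extends to filtered colimits of Soergel bimodules
and to their summands. These form a full subcategory of bimodules, since Soergel
bimodules are finitely presented. In particular $B_\p=B\otimes_RR_\p$ acts, for any
prime $\p\subset R$.

Call $w\in W$ \emph{$\p$-positive} if $w\alpha>0$ for all $\alpha\in\Delta_+$ with
$\alpha^\vee\in\p$. If $\alpha_s^\vee\notin\p$, then
$(B_s)_\p=R_\p\oplus(R_s)_\p$. By induction, $p:(D_w)_\p\to(R_w)_\p$ splits
whenever $w$ is $\p$-positive. For such $w$ we therefore have a functor
$M\mapsto R_wM$ from $\p$-local modules to $w\p$-local modules. These functors
compose associatively, so they are equivalences. By
Proposition~\ref{prop:ps}(iii),
\begin{equation}\label{eq:loc}
(M_w^\sigma)_{w\p}=R_w(P_\sigma)_\p\qquad
\text{if $\p\supset\q$ and $w$ is $\p$-positive.}
\end{equation}

The $\q$-positive elements are those of $W^I$. Put $C_\sigma=(P_\sigma)_\q$. Then
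$M_w^\sigma$ is the image of $p:D_wP_\sigma\to R_wC_\sigma$. For $w\in\W$ the space
\[
T_{w,\sigma}=\Hom(C_{w\sigma},R_wC_\sigma)=e_{w,\sigma}Q
\]
is one-dimensional, and there are products
$T_{w,w'\sigma}\times T_{w',\sigma}\to T_{ww',\sigma}$. By
Proposition~\ref{prop:ps}(iv) the nonzero elements of these spaces are
isomorphisms.

Let $w\in W^I$. The bimodule $(B_sR_w)_\q$ is $(R_w\oplus R_{sw})_\q$ if
$sw\in W^I$, and is $(R_wB_t)_\q$ with $t\in I$ otherwise. So if $B$ is a product
of bimodules $B_s$, then
\begin{equation}\label{eq:split}
B_\q\cong Y\oplus\bigoplus_{w\in W^I}(R_w)_\q^{\oplus n_w},
\end{equation}
where $Y$ is \emph{negligible}, that is, a summand of a sum of bimodules
$(B'B_t)_\q$ with $t\in I$. Negligible bimodules kill $C_\sigma$. Let $N_w(B)$ be the
quotient of $\Hom((R_w)_\q,B_\q)$ by $\q$ and by the maps which factor through
negligible bimodules. Since $R_wC_\sigma\ne0$, an endomorphism of $(R_w)_\q$ which
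factors in this way lies in $\q$. Hence $\dim_QN_w(B)=n_w$, and for all $B\in\HH$
\begin{equation}\label{eq:generic}
F_{\tau\sigma}(B)\otimes_AQ=\bigoplus_{w\in\W,\ w\sigma=\tau}
N_w(B)\otimes_QT_{w,\sigma}.
\end{equation}
The product on the right side comes from the tensor product of bimodule maps and
the product of the spaces $T$. The spaces $N_w(B)$ are the same for $\M$ and $\M'$.
So is the image $\Lambda(B)\subset N_1(B)$ of $\Hom_\HH(R,B)$.

\subsection{Bases}

Since $P_{w\sigma}$ is projective, $e_w=p\circ\tilde e_w$ for some
$\tilde e_w\in F_{w\sigma,\sigma}(D_w)$.

\begin{prop}\label{prop:basis}
Let $B$ be a product of bimodules $B_s$. There are morphisms $l_i:D_{w_i}\to B$ in
$\HH$, the same for $\M$ and $\M'$, such that for any choice of the $\tilde e_w$ the
elements $l_i\circ\tilde e_{w_i}$ with $w_i\in\W$ and $w_i\sigma=\tau$ form a basis
of the right $A$-module $F_{\tau\sigma}(B)$.

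Moreover $\Lambda(B)=F_{\sigma\sigma}(B)\cap N_1(B)$, this $A$-module is free, and
the product $\Lambda(B)\otimes_A\Lambda(B')\to\Lambda(BB')$ is split injective.
\end{prop}

\begin{proof}
We construct an ordered list of pairs $(w_i,l_i)$, with $w_i\in W^I$, which has the
following property. If $Y_i\subset BP_\sigma$ is the sum of the images of
$l_1,\dots,l_i$, then $l_i$ induces an isomorphism $M_{w_i}\cong Y_i/Y_{i-1}$, and
the last $Y_i$ is $BP_\sigma$. We are free to change the reduced word for $w_i$.

For $B=R$ take $(1,\mathrm{id})$. To pass from $B$ to $B_sB$, replace each pair
$(w,l)$ as follows. If $sw\notin W^I$, delete it. If $sw\in W^I$ and $sw>w$, replace
it by $(w,B_sl\circ\eta)$ and $(sw,B_sl)$. These two steps are justified by
Proposition~\ref{prop:ps}(iii). If $v=sw<w$, write $D_w=B_sD_v$, and let
$k:B_s\to B_sB_s$ be a complement to $B_s\eta$. As $B_sM_w$ is the cokernel of
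$B_s\eta$ on $B_sM_v$, the map $k$ induces $B_sM_v\cong B_sM_w$. We take
$(v,B_sl\circ k\circ\eta)$ and $(w,B_sl\circ k)$.

Applying the exact functor $\Hom(P_\tau,-)$ gives the basis. The number of pairs
with $w_i=w$ satisfies the same recursion as $n_w$ in \eqref{eq:split}. So the
$l_i$ with $w_i=1$ form a $Q$-basis of $N_1(B)$, and therefore an $A$-basis of
$F_{\sigma\sigma}(B)\cap N_1(B)$. This module is then $\Lambda(B)$. By construction,
the products of these basis elements for $B$ and $B'$ are distinct basis elements
for $BB'$.
\end{proof}

In particular $F_{\tau\sigma}=0$ unless $\tau\in\W\sigma$. So we may consider one
$\W$-orbit $\Sigma$ of top parameters at a time.

\begin{prop}\label{prop:mult}
\textup{(i)} If $\p\supset\q$ and $w\in\W$ is $\p$-positive, then $e_w$ gives an
isomorphism $(P_{w\sigma})_{w\p}\cong R_w(P_\sigma)_\p$.

\textup{(ii)} If $w,w'\in\W$ and $l(ww')=l(w)+l(w')$, then
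$e_w\cdot e_{w'}\in e_{ww'}A^\times$.
\end{prop}

\begin{proof}
For a simple reflection, (i) follows from Proposition~\ref{prop:ps}(iv) and
\eqref{eq:loc}. In general the product along a reduced word is an isomorphism. It
is a multiple of the generator $e_w$, so $e_w$ is an isomorphism too.

For (ii), note that $M_{ww'}^\sigma$ is the image of $D_wM_{w'}^\sigma$ in
$R_{ww'}C_\sigma$. It suffices to show that $e_w\cdot e_{w'}$ is a generator at each
prime $\p$ of height one in $A$. A minimal gallery crosses a wall at most once. So
either $w'$ is $\p$-positive, or $w$ is $w'\p$-positive. In the first case $e_{w'}$
identifies the localizations of $M_w^{w'\sigma}$ and $M_{ww'}^\sigma$. In the second
case the localization of $M^\sigma_{ww'}$ is $R_w(M_{w'}^\sigma)_{w'\p}$, and $e_w$
is invertible there. In both cases the claim follows.
\end{proof}

\section{The equivalence for regular infinitesimal characters.}

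Objects attached to $\M'$ now carry a prime. A \emph{lift} of
$(w,\sigma)\in\W\times\Sigma$ is a $Q$-linear isomorphism
$T_{w,\sigma}\to T'_{w,\sigma}$. It is \emph{integral} if it sends $e_w$ into
$e'_wA^\times$. Lifts can be multiplied, by using the products of the spaces $T$ and
$T'$. By \eqref{eq:generic}, a multiplicative family of lifts gives isomorphisms
\[
\phi:F_{\tau\sigma}(B)\otimes Q\to F'_{\tau\sigma}(B)\otimes Q,
\]
which are natural in $B$ and compatible with products. For $B\in\HH_{J(r)}$ only the
lifts of $1$ and $r$ are involved. An integral lift of $(r,\sigma)$ is
\emph{admissible} if $\phi(\tilde e_r)\in F'_{r\sigma,\sigma}(D_r)$. By
Proposition~\ref{prop:basis}, it then identifies $F_{r\sigma,\sigma}$ with
$F'_{r\sigma,\sigma}$ on $\HH_{J(r)}$.

\subsection{Rank one}

Fix a simple reflection $r\in\W$ and $\sigma\in\Sigma$. Put $\tau=r\sigma$, $a=a_r$,
$J=J(r)$ and $D=D_r$. By Proposition~\ref{prop:mult}(i),
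\[
c=e_{r,\tau}\cdot e_{r,\sigma}\ \in\ a^{\Z}A^\times .
\]
Write $\tilde e_{r,\sigma}=x+y$, where $x$ and $y$ are the components of $1$ and $r$
in \eqref{eq:generic}. If $\tau\ne\sigma$, then $x=0$.

Suppose that $\tau=\sigma$. For $B\in\HH_J$ and $f\in F_{\sigma\sigma}(B)$ with
components $f_1$ and $f_r$, we have $af+fa=2f_1a$. Hence $f_1a\in\Lambda(B)$. In
particular $\xi=xa$ lies in $\Lambda(D)$. Since $N_r(D)$ is one-dimensional,
$y\cdot y=\iota c$ for an element $\iota\in N_1(DD)$ which is the same in both
categories. Taking $f=\tilde e_r\cdot\tilde e_r$, we get
\begin{equation}\label{eq:square}
\iota\,c\,a^2\equiv-\xi\cdot\xi\pmod{\Lambda(DD)\,a}.
\end{equation}
We call $(r,\sigma)$ \emph{polar} if $\tau=\sigma$ and $x\notin\Lambda(D)$. In that
case $\xi\cdot\xi$ is not divisible by $a$, by Proposition~\ref{prop:basis}, so
$\iota c$ has a pole of order exactly two along $a=0$. If $\tau=\sigma$ and the pair
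is not polar, we choose $\tilde e_r$ with $x=0$. Then $\iota c\in\Lambda(DD)$, and
on $\HH_J$ the functor $F_{\sigma\sigma}$ is the direct sum of its two components.

\begin{prop}\label{prop:rankone}
We have $c/c'\in A^\times$, and $(r,\sigma)$ is polar in $\M$ if and only if it is
polar in $\M'$. If it is not polar, every integral lift is admissible. If it is
polar, the admissible lifts form one orbit of $1+aA$, and one of them has square
$1$.
\end{prop}

\begin{proof}
Suppose first that $c/c'$ is a unit. The order of the pole of $\iota c$ shows that
polarity agrees, and the non-polar case is then clear. In the polar case, the lift
$e_r\mapsto e'_rb$ sends $\tilde e_r$ to $\tilde e'_rb+(x-x'b)$. So it is admissible
exactly when $\xi\equiv\xi'b$ modulo $a$. By associativity $c$ and $c'$ are
$r$-invariant. Let $b$ be an invariant square root of $c/c'$, so that the lift has
square $1$. By \eqref{eq:square} and Proposition~\ref{prop:basis} we have
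$\xi\otimes\xi\equiv\xi'b\otimes\xi'b$, whence $\xi\equiv\pm\xi'b$. One of $\pm b$
gives an admissible lift.

It remains to show that $c/c'$ is a unit. Suppose it is not. Let $X$ be the sum of
the objects $B_wP_\upsilon$ with $w\in W_J$ and $\upsilon\in\{\sigma,\tau\}$, and let
$E=\End(X)$. Let $E_0\subset E$ be the subalgebra coming from morphisms in $\HH$.
Under adjunction it corresponds to the spaces $\Lambda$, so it is the same for $\M$
and $\M'$. Let $\mathsf a\in E_0$ be induced by $a\in\End(P_\upsilon)$.

\emph{Step 1: $E_0$ maps onto $E/\rad E$ and onto $E'/\rad E'$.}
This step is symmetric in the two categories, so we may assume that $a$ divides
$c/c'$. Then $(r,\sigma)$ is not polar in $\M$, since otherwise $\iota c'$ would have
a pole of order more than two. If $\tau=\sigma$, choose $b\in aA$ with
$b\,r(b)=c/c'$. If $\tau\ne\sigma$, put $b=c/c'$ and
$\phi(e_{r,\tau})=e'_{r,\tau}$. In both cases put
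$\phi(e_{r,\sigma})=e'_{r,\sigma}b$. These lifts are multiplicative, and
\begin{equation}\label{eq:small}
\phi(\tilde e_{r,\sigma})=\tilde e'_{r,\sigma}b-x'b,\qquad x'b\in\Lambda(D).
\end{equation}
By Proposition~\ref{prop:basis}, $\phi$ is an embedding $E\subset E'$ which is the
identity on $E_0$.

By (D2), the objects $X$ and $X'$ have the same number of indecomposable summands,
and the same number of isomorphism classes of them. So primitive idempotents of $E$
stay primitive in $E'$, and nonconjugate ones stay nonconjugate. Therefore the simple
$E'$-modules restrict to the distinct simple $E$-modules. Hence
$\rad E\subset\rad E'$ and $E/\rad E=E'/\rad E'$.

The algebra $E$ is the sum of $E_0$, which commutes with $\mathsf a$, and of its
$r$-component, which anticommutes with $\mathsf a$. Also $\mathsf a$ is topologically
nilpotent. So $\mathsf a\in\rad E\subset\rad E'$. If $\tau=\sigma$, then
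$E\subset E_0+\mathsf aE'$ by \eqref{eq:small}, and the claim follows. If
$\tau\ne\sigma$, then \eqref{eq:small} shows that every map
$B_vP_\tau\to B_wP_\sigma$ lies in the radical. So these objects have no common
summand, and the maps in the opposite direction lie in the radical too. The claim
follows again.

\emph{Step 2: this is impossible in $\M'$.}
The algebra $\End_\HH(B_w)$ is local. By Step~1, each nonzero $B_w\IC_\upsilon$ is
therefore indecomposable. By the relative hard Lefschetz theorem it is a simple
perverse sheaf, with no shift. By Step~1 again, these sheaves are pairwise
non-isomorphic. So every element of $E'$ of degree $\le0$ lies in $E_0$.

Choose $t\in J$ with $tr<r$, so that $B_tB_r\cong B_r[1]\oplus B_r[-1]$. By
Proposition~\ref{prop:degree}, there is an element of
$\Ext^d(\IC_\tau,B_r\IC_\sigma)$ with nonzero $r$-component, and $d\le1$. By
adjunction we get an element of $\Ext^{d-1}(B_t\IC_\tau,B_r\IC_\sigma)$ with nonzero
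$r$-component. It has degree $\le0$ and is not in $E_0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:polar}
If $d\le0$, then $(r,\sigma)$ is polar. In particular $r\sigma=\sigma$.
\end{prop}

\begin{proof}
Suppose not, and work in $\M'$. There is a nonzero morphism
$y:P_\tau\to B_rP_\sigma$ of degree $d$ which has only an $r$-component. The pair
$(r,\tau)$ has the same $d$. By adjunction it gives a nonzero morphism
$z:B_rP_\sigma\to P_\tau$ of the same kind. Then $yz$ has only a $1$-component, so it
comes from an endomorphism of $B_r$ of degree $2d\le0$. Thus $yz$ is a scalar.

On the other hand $R_rC_\sigma$ occurs once in $B_rC_\sigma$, and $yz$ is a nonzero
multiple of the projection onto it. Hence $B_rC_\sigma=R_rC_\sigma$. Apply $B_t$,
where $tr<r$. We get
$(R_rC_\sigma)^{\oplus2}\cong R_rC_\sigma\oplus R_{tr}C_\sigma$, compatibly with
the left action of $R$ and the right action of $A$. This is false, because $tr$ and
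$r$ differ on $\vv$.
\end{proof}

\subsection{The cocycle}

By Propositions~\ref{prop:mult}(ii) and~\ref{prop:rankone}, products of integral
lifts are integral. So the integral lifts form an extension of the action groupoid
$\W\ltimes\Sigma$ by $A^\times$. Let $\Gamma$ be its quotient by $1+\m$, which is a
central extension by $\C^\times$.

Let $W_{re}\subset\W$ be the normal subgroup generated by the reflections in real
roots. Fix $\sigma\in\Sigma$, with stabilizer $\W_\sigma$, and put
$N=W_{re}\cap\W_\sigma$.

\begin{prop}\label{prop:real}
The extension $\Gamma$ splits over $N$.
\end{prop}

\begin{proof}
The real roots form the set $\Delta\cap\vv$, and $W_I$ fixes them. So some $u\in W^I$
takes them to a subsystem $\Delta_J$ with $J\subset S$. Apply
Proposition~\ref{prop:one} to $\gamma=u\times\sigma$. The group $W_J$ preserves the
prime $u\q$, its elements are $u\q$-positive, and no coroot of $\Delta_J$ lies in
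$u\q$. So the localization of the algebra $B_J$ at $u\q$ is the skew group algebra
$\bigoplus_{w\in W_J}(R_w)_{u\q}$. Put $Z=R_{u^{-1}}(P_\delta)_{u\q}$. The
$B_J$-module structure on $P_\delta$ gives a multiplicative family of isomorphisms
$Z\cong R_wZ$ for $w\in W_{re}$.

By \eqref{eq:loc} and Proposition~\ref{prop:ps}(ii), the space $\Hom(Z,C_\sigma)$
has dimension one over $Q$. Let $f$ span it. For $w\in N$ there is a unique
$n_w\in T_{w,\sigma}$ such that $n_w\circ f$ is the composition of $Z\cong R_wZ$
with $R_w(f)$. By uniqueness the $n_w$ are multiplicative. The same construction in
$\M'$ gives $n'_w$, and $n_w\mapsto n'_w$ is a multiplicative family of lifts over
$N$.

Its failure to be integral is a $1$-cocycle of $N$ with values in
$Q^\times/A^\times$. This group is the permutation lattice on the primes of height
one, so its first cohomology vanishes. After conjugation by an element of $Q^\times$
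the family is integral.
\end{proof}

\begin{prop}\label{prop:cocycle}
There is a multiplicative family of integral lifts on $\W\ltimes\Sigma$ in which the
lifts of all simple reflections are admissible.
\end{prop}

\begin{proof}
\emph{Step 1: distinguished elements.}
For a polar pair $(r,\upsilon)$, all admissible lifts have the same image in
$\Gamma$. We call it \emph{distinguished}. It has square $1$.

Let $w\in\W$, and suppose that $r_1=wrw^{-1}$ is also simple. We claim that
$(r_1,w\upsilon)$ is polar, and that conjugation by a lift of $w$ preserves
distinguished elements. Let $\p\supset\q$ be the prime of the wall $a_r=0$. Replacing
$w$ by $wr$ if necessary, we may assume that $w$ is $\p$-positive. Then $w$ takes
$J(r)$ to $J(r_1)$, and $B\mapsto{}^wB=R_wBR_{w^{-1}}$ takes $\HH_{J(r)}$ to
$\HH_{J(r_1)}$. By Proposition~\ref{prop:mult}(i), conjugation by $e_w$ gives
\[
F_{\upsilon\upsilon}(B)_\p\cong F_{w\upsilon,w\upsilon}({}^wB)_{w\p},
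\qquad B\in\HH_{J(r)} .
\]
This map respects components, and on $N_1(B)$ it is the same for $\M$ and $\M'$. Both
polarity and admissibility of an integral lift can be tested at $\p$, since they are
conditions modulo $a_r$. The claim follows.

Now let $t\in\W$ be any reflection. Call $(t,\upsilon)$ polar if it is conjugate to a
polar pair with a simple reflection. By the claim, polar pairs have well-defined
distinguished elements $\tilde t\in\Gamma$, and these are permuted by conjugation.

Let $\W^0\subset\W_\sigma$ be generated by the reflections which are polar at
$\sigma$. They are closed under conjugation, so they are all the reflections of
$\W^0$. A finite real reflection group is presented by its reflections, with the
relations $t^2=1$ and the conjugation relations. Hence the elements $\tilde t$
generate a subgroup $\tilde\W^0\cong\W^0$. It is normal in the preimage
$\Gamma_\sigma$ of $\W_\sigma$.

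\emph{Step 2: $\W_\sigma=\W^0\,\Omega$ for an abelian subgroup $\Omega\subset N$.}
By Propositions~\ref{prop:degree} and~\ref{prop:polar}, every reflection of $\W$ is
polar at $\sigma$, except possibly the $s_\beta$ with $\beta$ real and
$\eps_\sigma(\beta)=-1$. Let $\rho_{re}\in\vv$ be half the sum of the positive real
roots. The group $\W$ is the product of $W_{re}$ and the stabilizer of $\rho_{re}$.
This stabilizer is generated by reflections, and none of them is in $W_{re}$. So it
lies in $\W^0$, and $\W_\sigma=\W^0N$.

The signs $\eps_\sigma$ define an element of the maximal torus of the adjoint group
with root system $(\Delta\cap\vv)^\vee$. Its stabilizer in $W_{re}$ is
$W_c\rtimes\Omega_0$, where $W_c$ is generated by the $s_\beta$ with
$\eps_\sigma(\beta)=1$. Here $\Omega_0$ is the component group of the centralizer of
this element. It embeds in the fundamental group \cite{Ste}, so it is abelian. Now
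$N$ preserves $\eps_\sigma$, and $W_c\subset N\cap\W^0$. So we can take
$\Omega=N\cap\Omega_0$.

\emph{Step 3: the splitting.}
By Step~2 and Proposition~\ref{prop:real}, the group $\Gamma_\sigma/\tilde\W^0$ is
abelian. As $\C^\times$ is divisible, it is a direct factor of this group. So
$\Gamma_\sigma$ has a splitting which contains $\tilde\W^0$. The group $1+\m$ is
uniquely divisible, so $H^2(\W_\sigma,1+\m)=0$, and the splitting comes from a
multiplicative family of integral lifts over $\W_\sigma$. Extend the family to the
groupoid by choosing an integral lift of one arrow from $\sigma$ to each other point
of $\Sigma$. By Step~1, the resulting lift of every polar pair has distinguished
image in $\Gamma$.

Let $(r,\upsilon)$ be polar with $r$ simple. Our lift differs from an admissible lift
of square $1$ by a factor $b\in1+\m$. Our lift also has square $1$, so $b\,r(b)=1$. On
the wall this gives $b^2=1$, and hence $b=1$ there. So our lift is admissible, by
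Proposition~\ref{prop:rankone}. For the other pairs $(r,\upsilon)$ every integral lift
is admissible.
\end{proof}

\begin{thm}\label{thm:regular}
There is an equivalence of $\HH$-module categories $\M\cong\M'$ which sends
$P_\sigma$ to $\IC_\sigma$ for every top parameter $\sigma$.
\end{thm}

\begin{proof}
For each orbit $\Sigma$ take the family of Proposition~\ref{prop:cocycle}. By
Proposition~\ref{prop:mult}(ii) we may take for $\tilde e_w$ the product of the
$\tilde e_r$ along a reduced word in $\W$. Since $\phi$ is multiplicative and the
lifts of the $r$ are admissible, $\phi(\tilde e_w)$ is a possible choice of
$\tilde e'_w$. By Proposition~\ref{prop:basis}, $\phi$ takes a basis of
$F_{\tau\sigma}(B)$ to a basis of $F'_{\tau\sigma}(B)$. So we have isomorphisms
$F_{\tau\sigma}\cong F'_{\tau\sigma}$ compatible with products, and the theorem
follows.
\end{proof}

\subsection{Simple modules}

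\begin{prop}\label{prop:labels}
The equivalence can be chosen so that it sends $P_\gamma$ to $\IC_\gamma$ for all
$\gamma$.
\end{prop}

\begin{proof}
Both categories are direct sums over the components $\check K\backslash\X$, and we
consider one component. The equivalence of Theorem~\ref{thm:regular} sends $P_\gamma$
to $\IC_{\pi\gamma}$ for a permutation $\pi$. It fixes the top parameters, and by
(D2) it preserves the multiplicity of $\IC_\delta$ in $B_s\IC_\gamma$.

Write $\gamma\xrightarrow{s}\delta$ if $\IC_\delta$ is a summand of $B_s\IC_\gamma$
and $\dim O_\delta>\dim O_\gamma$. Then $\overline{O_\delta}$ is the saturation of
$\overline{O_\gamma}$ by lines of type $s$. By \cite{LV} and (D3), the arrows with
label $s$ are as follows. If $\alpha_s$ is complex and $\vt_\gamma\alpha_s>0$, there is
one arrow $\gamma\to s\times\gamma$. The other arrows are Cayley transforms. They go
from the parameters for which $\alpha_s$ is real with $\eps=-1$ to those for which it
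is noncompact imaginary, and they link the parameters in triples. In a triple the
cross action of $s$ exchanges the two parameters on the same side and fixes the
third. Two sources in a triple have different orbits. A parameter on no arrow with
label $s$ is fixed by $s$.

If no arrow ends at $\delta$, then $\vt_\delta$ keeps all complex simple roots
positive and all imaginary simple roots are compact. So $\delta$ is top. By induction
on the dimension, every $\IC_\delta$ is a summand of some $B\IC_\sigma$ with $\sigma$
top and with support $\overline{O_\delta}$. Then $\IC_{\pi\delta}$ is a summand too,
so $O_{\pi\delta}\subset\overline{O_\delta}$. As $\pi$ has finite order,
$O_{\pi\delta}=O_\delta$. Hence $\pi$ preserves the arrows and commutes with the cross
action. It therefore preserves compactness of imaginary roots, since any of them can
be made simple by the cross action.

Call $\delta$ \emph{bottom} if $\eps_\delta$ is identically $1$. From any parameter
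we can reach a bottom one by cross actions and Cayley arrows, because each Cayley
arrow lowers $\dim V^\vt$. Fix a bottom parameter $\delta$. Then $\delta$ and
$\pi\delta$ lie in one $L$-packet. So they differ by the cross action of an element
$w$ of the imaginary Weyl group, and $w$ preserves the set of compact roots.

Let $L\subset G$ be the centralizer of the split part of the Cartan subgroup of
$\delta$. The Cartan involution of $L_{ad}$ is conjugation by a torus element which
is determined by the compact roots. So $w$ is represented in $L_{ad}(\mathbb R)$. The
kernel of $L/Z(G)\to L_{ad}$ is an induced torus, so $w$ is also represented in
$G_{ad}(\mathbb R)$. Thus $\delta$ and $\pi\delta$ are conjugate under
$G_{ad}(\mathbb R)$. Twisting by this group commutes with projective functors,
preserves $L$-packets and fixes the top parameters. After such a twist we have
$\pi\delta=\delta$.

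The tori in (D3) attached to bottom parameters are maximally split for $\Ad y$, so
they are conjugate under $\check K$. Each $L$-packet lies in one orbit of the cross
action. Hence the bottom parameters form one such orbit, and $\pi$ fixes them all.
Finally, if $\pi$ fixes the target of an arrow, it fixes the sources, since they have
different orbits. So $\pi$ is the identity.
\end{proof}

\section{Singular infinitesimal characters and the Peter-Weyl theorem.}
\label{sec:sing}

\subsection{Soergel's conjecture}

We now allow $\lambda$ to be singular. The definitions of $\mathcal A_\lambda$ and
$\IC_\gamma$ are as before, with $R$ replaced by the completion of $Z(\g)$ at
$\lambda$, and with $\X$ replaced by the partial flag variety of $\check H$
determined by $\lambda$.

\begin{thm}\label{thm:main}
For every $\GR$ and every $\lambda$ there is an isomorphism of algebras
\[
\mathcal A_\lambda\ \cong\ \prod_{k\ge0}\ \bigoplus_{\gamma,\delta}
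\Ext^k(\IC_\gamma,\IC_\delta),
\]
which sends the identity of $P_\gamma$ to the identity of $\IC_\gamma$. Consequently
the equivalence \eqref{eq:conj} holds, for right modules, and it sends $L_\gamma$ to
the simple module attached to $\IC_\gamma$. There are no Ext groups between sheaves
attached to inequivalent strong real forms.
\end{thm}

\begin{proof}
For regular $\lambda$ the isomorphism is Theorem~\ref{thm:regular} with
Proposition~\ref{prop:labels}. For the last statement, adjunction,
Proposition~\ref{prop:ps}(i) and (D2) reduce us to
$\Ext^\bullet(\IC_\delta,\IC_\sigma)$ with $\sigma$ top. This vanishes by cleanness
and (D1).

In general, add to $\lambda$ an element of the root lattice to get a regular weight
$\mu$, such that $\lambda$ lies in the closure of the integral chamber of $\mu$. Let
$W_J$ be the stabilizer of $\lambda$, and let $\M,\M'$ be the categories for $\mu$.

Let $\psi$ be the translation from $\mu$ to $\lambda$, with adjoint $\psi^*$. Both
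functors preserve projectives, and $\psi\psi^*$ is a sum of copies of the identity. So
every projective module for $\lambda$ is a summand of some $\psi X$ with $X\in\M$. By
Section~\ref{sec:HC},
\[
\Hom(\psi X,\psi Y)=\Hom(X,B_JY),
\]
and composition is given by the multiplication of the algebra $B_J$.

On the geometric side $\check H$ and $\check K$ are the same for $\lambda$ and $\mu$.
Let $\pi$ be the projection from $\X$ to the partial flag variety of type $J$. By the
decomposition theorem, every $\IC_\gamma$ for $\lambda$ is a summand of
$\pi_*\pi^!\IC_\gamma$. Under hypercohomology, $\pi_*$ and $\pi^!$ become restriction
and coinduction for $R^{W_J}\subset R$. So the monad $\pi^!\pi_*$ is again the algebra
$B_J$.

Thus both categories for $\lambda$ are obtained in the same way from the
$\HH$-module categories $\M\cong\M'$: take the free $B_J$-modules and add their
summands. So they are equivalent, and the equivalence intertwines $\psi^*$ with
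$\pi^!$. The module $\psi^*P_\gamma$ is the projective cover of the unique simple
module which translates to $L_\gamma$. The Langlands correspondence attaches to that
simple module a shift of $\pi^!\IC_\gamma$ \cite[Chapter 16]{ABV}. Hence $P_\gamma$
goes to $\IC_\gamma$. The vanishing between different strong real forms passes from
$\mu$ to $\lambda$ by adjunction.
\end{proof}

\subsection{The regular representation of $\GR$}

Let $\mathfrak R(\GR)_\lambda$ be the space of functions on $\GR$ spanned by the
$K$-finite matrix elements of the modules in $\HC_\lambda$. Let a star denote the
$K$-finite continuous dual. We get the following analogue of \eqref{eq:styrkas} and
of the description of its layers in \cite{St}.

\begin{cor}\label{cor:PW}
There is an isomorphism of $(\g\oplus\g,K\times K)$-modules
\[
\mathfrak R(\GR)_\lambda\cong
\mathcal P_\lambda^*\otimes_{\mathcal A_\lambda}\mathcal P_\lambda .
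\]
This module has an exhaustive increasing filtration with semisimple layers
\[
\operatorname{Gr}^k\mathfrak R(\GR)_\lambda\cong\bigoplus_{\gamma,\delta}
L_\gamma^*\otimes L_\delta\otimes\Ext^k(\IC_\gamma,\IC_\delta)^*,\qquad k\ge0 .
\]
\end{cor}

\begin{proof}
The space $\mathfrak R(\GR)_\lambda$ is the $K\times K$-finite continuous dual of the
Hecke algebra of $(\g,K)$, completed at $\lambda$. This algebra is Morita equivalent
to $\mathcal A_\lambda^{op}$ by means of $\mathcal P_\lambda$, which gives the first
statement. By Theorem~\ref{thm:main}, the algebra $\mathcal A_\lambda$ is complete for
a filtration by two-sided ideals whose layers are the semisimple bimodules
$\bigoplus\Ext^k(\IC_\gamma,\IC_\delta)$. The corresponding ideals of the Hecke
algebra have layers
$\bigoplus L_\gamma\otimes\Ext^k(\IC_\gamma,\IC_\delta)\otimes L_\delta^*$. Their
annihilators form the required filtration.
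\end{proof}

\end{document}
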